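\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\title[Kirchberg's embedding problem for $\mathrm{SL}_n(\mathbb Z)$]{Kirchberg's embedding problem for the full C*-algebra of $\mathrm{SL}_n(\mathbb Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{remark}
\newtheorem{claim}{Claim}
\newenvironment{claimproof}{\par\noindent\emph{Proof of Claim}.\space}{\hfill $\blacksquare$\par\medskip}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Hi}{\mathcal H}
\newcommand{\B}{\mathcal B}
\newcommand{\Ot}{\mathcal O_2}
\newcommand{\Cs}{\mathrm C^*}
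\newcommand{\Ct}{\mathrm C}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\E}{\mathsf E}
\newcommand{\eps}{\varepsilon}
\newcommand{\bl}{{\boldsymbol\lambda}}
\newcommand{\bP}{\mathbf P}

\begin{document}

\begin{abstract}
{\it Kirchberg's embedding problem} asks whether a separable C*-algebra embeds into the norm ultrapower of the Cuntz algebra $\Ot$. It is shown that the answer is negative for the full group C*-algebra $\Cs(\SL_n(\Z))$ whenever $n\geq 13$. In fact this algebra has a nonzero element which vanishes under every $*$-homomorphism into an ultraproduct of exact C*-algebras. Non-embeddability is also established for the arithmetic subgroups of almost $\Q$-simple groups of $\Q$-rank at least $13$, and for full crossed products of odd spheres by dense Kazhdan subgroups of $\SU(d)$.
\end{abstract}

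\maketitle

\section{Introduction}

There are several ways in which one may try to model a separable C*-algebra $A$ on well understood algebras. Among the most demanding is residual finite dimensionality, which requires that finite dimensional representations separate the points of $A$. If the representations need only be approximately multiplicative in norm, one obtains the MF property, i.e., embeddability into an ultraproduct of matrix algebras. A much weaker requirement is that $A$ embed into an ultraproduct of exact C*-algebras. The principal example of such an ultraproduct is the norm ultrapower $\Ot^\omega$ of the Cuntz algebra, since $\Ot$ contains every separable exact C*-algebra (see \cite{kp}). {\it Kirchberg's embedding problem} asks whether $A$ embeds into $\Ot^\omega$ (see \cite{gs}).

This paper is concerned with Kirchberg's problem for the C*-algebras of $\SL_n(\Z)$. The reduced C*-algebra of a linear group is exact (see \cite{ghw}), so only the full C*-algebra is at issue. It follows from a theorem of Choi that $\Cs(\SL_2(\Z))$ is residually finite dimensional (see \cite{choi}), and Shulman recently showed that $\Cs(\Z^2\rtimes\SL_2(\Z))$ is MF (see \cite{shulman}). For $n\geq3$, Bekka proved that $\Cs(\SL_n(\Z))$ is not residually finite dimensional and, in answer to another question of Kirchberg, that it has no faithful tracial state (see \cite{b99,b07}). Neither fact obstructs an embedding into $\Ot^\omega$, which has no tracial states at all. Indeed, no counterexample to the embedding problem was known before the following result of September 2026.

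\begin{theorem}[OpenAI \cite{oai}]\label{oai}
Let $G=\Z[1/2]^3\rtimes(\SL_3(\Z)\times\Z)$, where the generator of $\Z$ acts by multiplication by $2$. Then $\Cs(G)$ does not embed unitally into $B^\omega$ for any unital nuclear C*-algebra $B$.
\end{theorem}

The group in Theorem \ref{oai} had appeared shortly before in work of Sauers and of Eckhardt on infinite group C*-algebras and non-MF groups (see the account in \cite[Section 1.1]{oai}). These arguments exploit the fact that the Kazhdan group $\Z^3\rtimes\SL_3(\Z)$ is conjugate in $G$ to its proper subgroup $(2\Z)^3\rtimes\SL_3(\Z)$. This configuration cannot occur in $\GL_n(\Z)$, whose abelian subgroups are finitely generated. To our knowledge, Kirchberg's problem has remained open for $\Cs(\SL_n(\Z))$ for every $n\geq3$, and no group of integer matrices was known to give a counterexample. We settle the problem for all but finitely many $n$.

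\begin{theorem}\label{intro main}
Let $n\geq13$. There is a nonzero positive element of $\Cs(\SL_n(\Z))$ which lies in the kernel of every $*$-homomorphism from $\Cs(\SL_n(\Z))$ into an ultraproduct of exact C*-algebras. In particular, $\Cs(\SL_n(\Z))$ does not embed into $\Ot^\omega$.
\end{theorem}

\noindent The cases $3\leq n\leq12$ are not decided here.

Theorem \ref{intro main} is deduced from a general obstruction for crossed products, Theorem \ref{main thm}, whose simplest instance is the following.

\begin{theorem}\label{intro sphere}
Let $d\geq2$ and let $\Lambda$ be a dense subgroup of $\SU(d)$ which has property \textup{(T)} as a discrete group. Then the full crossed product $\Ct(S^{2d-1})\rtimes\Lambda$ does not embed into an ultraproduct of exact C*-algebras.
\end{theorem}

The outline of the argument is taken from \cite{oai}, which builds on a method of Wassermann \cite{wa}. A tuple of unitaries in an exact C*-algebra can approximately contain only finitely many finite dimensional irreducible representations of a Kazhdan group, and one contradicts this by manufacturing new representations from old ones. In \cite{oai} they are obtained by induction along the self-embedding of the Kazhdan group. Here they are obtained by multiplying with the coordinate functions of a sphere, which raises highest weights. We then find suitable spheres in a $12$-dimensional torus, and show that a single element of a group C*-algebra records whether a representation has an invariant vector supported on them.

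The obstruction is proved in Section 3. In Section 4 it is applied to $\SL_n(\Z)$ and to other arithmetic groups.

\section{Background and Notation}

Representations of groups are unitary, and representations of unital C*-algebras are unital. Inner products are linear in the first variable.

\subsection{Exactness and ultraproducts}\label{ultra}

A C*-algebra $B$ is {\it exact} if the kernel of $B\otimes_{\min}M\to B\otimes_{\min}(M/J)$ is $B\otimes_{\min}J$ whenever $J$ is a closed two-sided ideal of a C*-algebra $M$. Nuclear C*-algebras, such as $\Ot$, are exact, and exactness passes to subalgebras and matrix amplifications (see \cite{bo}).

Let $\omega$ be an ultrafilter on $\N$. A statement holds for {\it almost all} $k$ if it holds on a set belonging to $\omega$. The {\it ultraproduct} $\prod_\omega B_k$ of C*-algebras $B_k$ is the algebra of bounded sequences $(b_k)$, $b_k\in B_k$, modulo those with $\lim_\omega\|b_k\|=0$. Its norm is $\lim_\omega\|b_k\|$. Projections in $\prod_\omega B_k$ are represented by sequences of projections and, when the $B_k$ are unital, unitaries are represented by sequences of unitaries.

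We will call a C*-algebra {\it embeddable} if it admits an injective $*$-homomorphism into an ultraproduct of exact C*-algebras. This property also passes to subalgebras and matrix amplifications.

\subsection{Induced representations and crossed products}

The following standard observation lets us move between a group and its subgroups.

\begin{lemma}\label{subgroup}
Let $H$ be a subgroup of a discrete group $G$. The canonical map $\Cs(H)\to\Cs(G)$ is injective. If $H$ has finite index, then $\Cs(G)$ is embeddable if and only if $\Cs(H)$ is.
\end{lemma}

\begin{proof}
The first assertion holds because each representation $\sigma$ of $H$ is contained in $(\Ind_H^G\sigma)|_H$. If $[G:H]=m$, a choice of coset representatives gives a $*$-homomorphism $\Cs(G)\to M_m(\Cs(H))$ whose composition with $\mathrm{id}\otimes\sigma$ is $\Ind_H^G\sigma$. It is injective because each representation $\pi$ of $G$ is contained in $\Ind_H^G(\pi|_H)\cong\pi\otimes\ell^2(G/H)$.
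\end{proof}

Let a discrete group $\Gamma$ act on a compact metrizable space $X$. We write $\Ct(X)\rtimes\Gamma$ for the full crossed product. If $\pi$ is a representation of it, then $\E_\pi$ denotes the spectral measure of $\pi|_{\Ct(X)}$, and $\E_\pi(f)=\int f\,d\E_\pi$ for bounded Borel functions $f$. We have
$$\pi(g)\E_\pi(f)\pi(g)^*=\E_\pi(f\circ g^{-1})\qquad(g\in\Gamma).$$
In particular, if $\xi$ is a unit vector fixed by a subgroup $\Lambda$, then $\langle\E_\pi(\cdot)\xi,\xi\rangle$ is a $\Lambda$-invariant probability measure on $X$.

\subsection{Property (T)}\label{T}

For a finite family $u=(u_s)_{s\in S}$ of unitaries, put
$$L(u)=\sum_{s\in S}(u_s-1)^*(u_s-1).$$
A discrete group $\Lambda$ has {\it property} (T), or is a {\it Kazhdan group}, if it has a finite generating set $S$ and a constant $\kappa>0$ such that $L(\sigma|_S)\geq\kappa$ for every representation $\sigma$ without nonzero invariant vectors. In this case there is a projection $p\in\Cs(\Lambda)$, the {\it Kazhdan projection}, which acts in each representation as the projection onto the invariant vectors. We use the same letter for its image in a crossed product. Lattices in $\SL_3(\R)$ have property (T). These facts can be found in \cite{bhv,bo}.

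If $u$ is an $S$-tuple of unitaries in a unital C*-algebra and $\rho$ is a finite dimensional representation of $\Lambda$, we let $\delta(u,\rho)$ be the minimum of the spectrum of $L\big((u_s\otimes\rho(s))_{s\in S}\big)$.

\subsection{Representations of $\SU(d)$}\label{SU}

Let $d\geq2$ and $W=\C^d$, with standard basis $e_1,\dots,e_d$ and corresponding weights $\eps_1,\dots,\eps_d$. The irreducible representations $(\rho_\lambda,V_\lambda)$ of $\SU(d)$ are indexed by the {\it dominant weights}, i.e., the integer vectors $\lambda$ with nonincreasing entries, taken modulo $(1,\dots,1)$. They extend to the irreducible rational representations of $\SL_d(\C)$. Let $n_\lambda=\dim V_\lambda$ and fix a unit highest weight vector $v_\lambda\in V_\lambda$. The {\it height} of $\lambda=(l_1,\dots,l_d)$ is
$$h(\lambda)=\sum_{i=1}^d(l_i-l_d).$$

By Pieri's rule, $V_\lambda\otimes W$ is the multiplicity free sum of the $V_{\lambda+\eps_j}$ for which $\lambda+\eps_j$ is dominant. Let $P_{\lambda,j}$ be the projection onto $V_{\lambda+\eps_j}$, with $P_{\lambda,j}=0$ if this weight is not dominant, and put
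$$P_\lambda^+=P_{\lambda,1}+\dots+P_{\lambda,d-1}.$$
The conjugate space $\overline W$ has highest weight vector $\bar e_d$, and $v_\lambda\otimes\bar e_d$ generates a copy of $V_{\lambda-\eps_d}$ in $V_\lambda\otimes\overline W$. Let $P_\lambda^-$ be the projection onto this copy. Weyl's dimension formula gives $n_{\lambda-\eps_d}\geq n_\lambda$. We refer to \cite{fh} for all of this. Note that
\begin{equation}\label{heights}
h(\lambda+\eps_j)=h(\lambda)+1\quad(j<d),\qquad h(\lambda-\eps_d)=h(\lambda)+d-1.
\end{equation}

\section{Main result}

Let a discrete group $\Gamma$ act on a compact metrizable space $X$, let $\Lambda$ be a subgroup of $\Gamma$ with property (T) and Kazhdan projection $p$, and let $Y$ be a $\Lambda$-invariant Borel subset of $X$. For a representation $\pi$ of $\Ct(X)\rtimes\Gamma$, the operator $\E_\pi(Y)\pi(p)$ is the projection onto the $\Lambda$-invariant vectors supported on $Y$. We say that $x\in\Ct(X)\rtimes\Gamma$ {\it detects} $Y$ if, for every $\pi$,
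$$\|\pi(x)\|=\begin{cases}1,&\text{if }\E_\pi(Y)\pi(p)\neq0,\\0,&\text{if }\E_\pi(Y)\pi(p)=0.\end{cases}$$

\begin{theorem}\label{main thm}
Let $\Gamma$, $\Lambda$, $X$ and $Y$ be as above, and let $d\geq2$. Suppose that
\begin{enumerate}
\item $\varphi\colon\Gamma\to\SU(d)$ is a homomorphism such that $\varphi(\Lambda)$ is Zariski dense in $\SL_d(\C)$, and
\item $F\colon Y\to S^{2d-1}\subset\C^d$ is a Borel map such that $F(gy)=\varphi(g)F(y)$ for $g\in\Lambda$ and $y\in Y$.
\end{enumerate}
If $x$ detects $Y$, then $\Phi(x)=0$ for every $*$-homomorphism $\Phi$ from $\Ct(X)\rtimes\Gamma$ into an ultraproduct of exact C*-algebras.
\end{theorem}

Two lemmas are needed. The first is proved in \cite[Section 4]{oai} for nuclear algebras. We reproduce the argument, with the last step changed so that it only uses exactness. Let $S$ and $\kappa$ be as in Section \ref{T} and put $b=\kappa^2/(4|S|)$.

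\begin{lemma}\label{finite}
Let $u$ be an $S$-tuple of unitaries in a unital exact C*-algebra $B$. Up to equivalence, only finitely many finite dimensional irreducible representations $\rho$ of $\Lambda$ satisfy $\delta(u,\rho)<b/2$.
\end{lemma}

\begin{proof}
Suppose that $(\rho_j,V_j)$, $j\in\N$, are pairwise inequivalent representations of this kind. Put $M=\prod_j\B(V_j)$ and $J=\bigoplus_j\B(V_j)$. Represent $B$ and $M/J$ faithfully on Hilbert spaces $\Hi$ and $\mathcal K$, and let $\sigma$ be the representation of $\Lambda$ on $\mathcal K$ determined by $(\rho_j)_j$.

If $\tau$ is a finite dimensional irreducible representation of $\Lambda$, then $\rho_j\otimes\bar\tau$ has a nonzero invariant vector for at most one $j$. Hence $L((\sigma\otimes\bar\tau)|_S)\geq\kappa$, and $\sigma$ does not contain $\tau$. It follows that no nonzero Hilbert--Schmidt operator commutes with $\sigma(\Lambda)$.

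Let $\xi\in\Hi\otimes\mathcal K$ be a unit vector, and let $T$ be the density operator of the state $c\mapsto\langle(1\otimes c)\xi,\xi\rangle$ on $\B(\mathcal K)$. The density operator corresponding to $\xi_s=(u_s\otimes\sigma(s))\xi$ is $\sigma(s)T\sigma(s)^*$. By the Powers--St\o rmer inequality \cite[Lemma 4.1]{ps},
$$\|\sigma(s)T^{1/2}\sigma(s)^*-T^{1/2}\|_2^2\leq\|\sigma(s)T\sigma(s)^*-T\|_1\leq2\|\xi_s-\xi\|.$$
Applying property (T) to the conjugation action on Hilbert--Schmidt operators, we get
$$\kappa\leq2\sum_{s\in S}\|\xi_s-\xi\|\leq2|S|^{1/2}\Big(\sum_{s\in S}\|\xi_s-\xi\|^2\Big)^{1/2}.$$
Thus the element $L=L\big((u_s\otimes(\rho_j(s))_j)_{s\in S}\big)$ of $B\otimes_{\min}M$ has image at least $b$ in $B\otimes_{\min}(M/J)$. Since $B$ is exact, $(b-L)_+$ belongs to $B\otimes_{\min}J$, so the norms of its coordinates tend to zero. But the $j$-th coordinate has norm $b-\delta(u,\rho_j)>b/2$, a contradiction.
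\end{proof}

The second lemma is a computation with coherent states, in the sense of \cite{per}. What matters is that the estimate is uniform in $\lambda$.

\begin{lemma}\label{raise}
For every dominant weight $\lambda$, every $v\in V_\lambda$ and every $z\in W$,
$$\|P_\lambda^+(v\otimes z)\|^2+\|P_\lambda^-(v\otimes\bar z)\|^2\geq\|v\|^2\|z\|^2.$$
\end{lemma}

\begin{proof}
Put $P=P_{\lambda,d}=1-P_\lambda^+$. We must show that $\|P_\lambda^-(v\otimes\bar z)\|\geq\|P(v\otimes z)\|$, and so we may assume that $\nu=\lambda+\eps_d$ is dominant.

As $\lambda=\nu-\eps_d$, there is an isometric intertwiner $\iota\colon V_\lambda\to V_\nu\otimes\overline W$ with $\iota v_\lambda=v_\nu\otimes\bar e_d$. Define an intertwiner $T\colon V_\lambda\otimes W\to V_\nu$ by
$$\langle T(v'\otimes z'),w\rangle=\langle\iota v',w\otimes\bar z'\rangle\qquad(v'\in V_\lambda,\ z'\in W,\ w\in V_\nu).$$
The Hilbert--Schmidt norms of $T$ and $\iota$ agree, so $\mathrm{Tr}(T^*T)=n_\lambda$. By Schur's lemma, $T^*T=(n_\lambda/n_\nu)P$. Since $T(v_\lambda\otimes e_d)=v_\nu$, we obtain
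$$\|P(v_\lambda\otimes e_d)\|^2=n_\nu/n_\lambda.$$

Now consider the integral, with respect to normalized Haar measure,
$$I=\int_{\SU(d)}|\langle v,\rho_\lambda(g)v_\lambda\rangle|^2\,|\langle z,ge_d\rangle|^2\,dg.$$
The integrand is the squared modulus of a matrix coefficient of $V_\lambda\otimes\overline W$, and also of one of $V_\lambda\otimes W$. The Schur orthogonality relations for these two representations give
$$\frac{\|P_\lambda^-(v\otimes\bar z)\|^2}{n_{\lambda-\eps_d}}=I\geq\frac{\|P(v\otimes z)\|^2\,\|P(v_\lambda\otimes e_d)\|^2}{n_\nu}=\frac{\|P(v\otimes z)\|^2}{n_\lambda},$$
where we have discarded the nonnegative contributions of the other summands of $V_\lambda\otimes W$. The lemma follows because $n_{\lambda-\eps_d}\geq n_\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main thm}]
Put $A=\Ct(X)\rtimes\Gamma$. Suppose that $\Phi\colon A\to\prod_\omega B_k$ is a $*$-homomorphism with each $B_k$ exact and $\Phi(x)\neq0$. After cutting down by projections which represent $\Phi(1)$, we may assume that the $B_k$ are nonzero and unital and that $\Phi$ is unital.

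We regard representations of $\SU(d)$ as representations of $\Gamma$ by way of $\varphi$. By Zariski density, the restrictions of the $\rho_\lambda$ to $\Lambda$ are irreducible and pairwise inequivalent. Given a sequence $\bl=(\lambda_k)$ of dominant weights, defined for almost all $k$, put
$$\mathcal C_\bl=\prod\nolimits_\omega\big(B_k\otimes\B(V_{\lambda_k})\big).$$
This algebra contains commuting unital copies of $\prod_\omega B_k$ and of $\mathcal N_\bl=\prod_\omega\B(V_{\lambda_k})$. The formulas
$$\Phi_\bl(f)=\Phi(f)\quad(f\in\Ct(X)),\qquad\Phi_\bl(g)=\Phi(g)\cdot(\rho_{\lambda_k}(g))_k\quad(g\in\Gamma)$$
therefore define a covariant pair, and so a $*$-homomorphism $\Phi_\bl\colon A\to\mathcal C_\bl$. Call $\bl$ {\it active} if $\Phi_\bl(x)\neq0$. By assumption, the zero sequence is active.

\begin{claim}\label{sets}
There are finite sets $D_k$ of dominant weights such that a sequence $\bl$ is active if and only if $\lambda_k\in D_k$ for almost all $k$.
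\end{claim}

\begin{claimproof}
Choose $S$-tuples $u_k$ of unitaries in $B_k$ which represent $(\Phi(s))_{s\in S}$. Choose also a finite sum $a=\sum_gf_g\,g\in A$ with $\|x-a\|<1/4$, and representatives $(a_{g,k})_k$ of the elements $\Phi(f_g\,g)$. Define
$$a_k(\lambda)=\sum_ga_{g,k}\otimes\rho_\lambda(g),\qquad D_k=\big\{\lambda:\ \delta(u_k,\rho_\lambda)<b/2\ \text{ and }\ \|a_k(\lambda)\|>1/2\big\}.$$
Each $D_k$ is finite by Lemma \ref{finite}, and $\|\Phi_\bl(a)\|=\lim_\omega\|a_k(\lambda_k)\|$ for every $\bl$.

If $\lambda_k\in D_k$ for almost all $k$, then $\|\Phi_\bl(a)\|\geq1/2$ and hence $\Phi_\bl(x)\neq0$. Conversely, let $\bl$ be active. Since $x$ detects $Y$, composing with a faithful representation of $\mathcal C_\bl$ shows that $\|\Phi_\bl(x)\|=1$ and $\Phi_\bl(p)\neq0$. The former gives $\lim_\omega\|a_k(\lambda_k)\|\geq3/4$. The latter shows that $L(\Phi_\bl|_S)$ is not invertible, so that $\lim_\omega\delta(u_k,\rho_{\lambda_k})=0$. Thus $\lambda_k\in D_k$ for almost all $k$.
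\end{claimproof}

\begin{claim}\label{step}
If $\bl$ is active, then there is an active sequence $(\mu_k)$ with $h(\mu_k)>h(\lambda_k)$ for almost all $k$.
\end{claim}

\begin{claimproof}
Represent $\mathcal C_\bl$ faithfully on a Hilbert space $\Hi$, let $\pi$ be the resulting representation of $A$, and write $\E=\E_\pi$. Since $\pi(x)\neq0$, there is a $\Lambda$-invariant unit vector $\xi$ with $\E(Y)\xi=\xi$. Extend the coordinates $F_1,\dots,F_d$ of $F$ by zero outside $Y$, and put
$$Z_i=\E(F_i),\qquad\xi^+=\sum_{i=1}^dZ_i\xi\otimes e_i\in\Hi\otimes W,\qquad\xi^-=\sum_{i=1}^dZ_i^*\xi\otimes\bar e_i\in\Hi\otimes\overline W.$$
Let $\pi^+$ and $\pi^-$ be the representations of $A$ on these two spaces in which $f\in\Ct(X)$ acts as $\pi(f)\otimes1$, and $g\in\Gamma$ acts as $\pi(g)\otimes\varphi(g)$ and $\pi(g)\otimes\overline{\varphi(g)}$, respectively. For $g\in\Lambda$, the equivariance of $F$ gives
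$$\pi^+(g)\xi^+=\sum_i\E(F_i\circ g^{-1})\xi\otimes\varphi(g)e_i=\xi^+,$$
and likewise $\pi^-(g)\xi^-=\xi^-$. So $\xi^\pm$ are $\Lambda$-invariant vectors supported on $Y$.

The sequences $(P_{\lambda_k,j})_k$ and $(P^-_{\lambda_k})_k$ define projections
$$\bP_j\in\mathcal N_\bl\otimes\B(W),\qquad\bP^-\in\mathcal N_\bl\otimes\B(\overline W),$$
which commute with $\pi^+(A)$ and $\pi^-(A)$, respectively. Put $\bP^+=\bP_1+\dots+\bP_{d-1}$, and let $\bP^\pm_{il}\in\mathcal N_\bl$ be the matrix entries of $\bP^\pm$ in the bases $(e_i)$ and $(\bar e_i)$. Lemma \ref{raise}, applied in each coordinate $k$, says that
$$\Theta(z):=\sum_{i,l}\big(\bar z_iz_l\,\bP^+_{il}+z_i\bar z_l\,\bP^-_{il}\big)\geq1\qquad(z\in S^{2d-1}).$$
The algebra $\mathcal N_\bl$ commutes with $\pi(\Ct(X))$, and hence with $\E$. Together with $f\mapsto\E(f\circ F)$, it therefore gives a unital representation of $\Ct(S^{2d-1},\mathcal N_\bl)=\Ct(S^{2d-1})\otimes_{\max}\mathcal N_\bl$ on $\E(Y)\Hi$. Applying this representation to $\Theta$, we find
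$$\|\bP^+\xi^+\|^2+\|\bP^-\xi^-\|^2=\sum_{i,l}\big\langle(Z_i^*\bP^+_{il}Z_l+Z_i\bP^-_{il}Z_l^*)\xi,\xi\big\rangle\geq1.$$

So either $\bP_j\xi^+\neq0$ for some $j<d$, or $\bP^-\xi^-\neq0$. In the first case $\bP_j\neq0$, and so $\mu_k=\lambda_k+\eps_j$ is dominant for almost all $k$. The subrepresentation of $\pi^+$ on the range of $\bP_j$ has a nonzero $\Lambda$-invariant vector supported on $Y$, namely $\bP_j\xi^+$, and hence does not vanish on $x$. This subrepresentation factors through $\Phi_{\boldsymbol\mu}$, by way of the identification
$$\bP_j\big(\mathcal C_\bl\otimes\B(W)\big)\bP_j=\prod\nolimits_\omega\big(B_k\otimes\B(V_{\mu_k})\big).$$
Thus $\boldsymbol\mu=(\mu_k)$ is active. In the second case, the same argument applied to $\pi^-$ shows that $\mu_k=\lambda_k-\eps_d$ defines an active sequence. In both cases the heights increase, by \eqref{heights}.
\end{claimproof}

Since the zero sequence is active, $D_k$ is nonempty for almost all $k$. For these $k$, choose $\lambda_k\in D_k$ of maximal height. The sequence $(\lambda_k)$ is active by Claim \ref{sets}. Claims \ref{step} and \ref{sets} now give, for almost all $k$, an element of $D_k$ of greater height than $\lambda_k$. This contradiction proves the theorem.
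\end{proof}

Theorem \ref{intro sphere} is contained in the following corollary.

\begin{corollary}
Let $d\geq2$ and let $\Lambda$ be a dense subgroup of $\SU(d)$ with property \textup{(T)}. If a representation $\pi$ of $A=\Ct(S^{2d-1})\rtimes\Lambda$ has a nonzero $\Lambda$-invariant vector, then $\pi(A)$ is not embeddable. In particular, neither $A$ nor its image in $\B(\mathrm L^2(S^{2d-1}))$ is embeddable.
\end{corollary}

\begin{proof}
Apply Theorem \ref{main thm} with $\Gamma=\Lambda$, $X=Y=S^{2d-1}$, $F=\mathrm{id}$ and $x=p$. For the last statement, note that $p$ fixes the constant functions in $\mathrm L^2(S^{2d-1})$.
\end{proof}

\section{Full C*-algebras of arithmetic groups}

We now realize the hypotheses of Theorem \ref{main thm} in a group of integer matrices. Let $R=\Z[\alpha]$, where $\alpha^4=2$, let $\tau$ be the automorphism of $R$ with $\tau(\alpha)=-\alpha$, and put
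$$\Lambda=\{g\in\SL_3(R):\tau(g)^{\mathsf T}g=1\}.$$
The ring $R$ has two real embeddings $\sigma_\pm\colon\alpha\mapsto\pm2^{1/4}$, which are exchanged by $\tau$. It also has the complex embedding $\sigma_0\colon\alpha\mapsto i2^{1/4}$, which turns $\tau$ into complex conjugation. So $\sigma_-(g)$ is the inverse transpose of $\sigma_+(g)$, and $\sigma_0(g)\in\SU(3)$, for every $g\in\Lambda$.

The group $\Lambda$ is an arithmetic subgroup of a special unitary group over $\Q(\sqrt2)$. By the theorem of Borel and Harish-Chandra \cite{bh}, the map $(\sigma_+,\sigma_0)$ embeds it as a lattice in $\SL_3(\R)\times\SU(3)$. As the second factor is compact, $\sigma_+(\Lambda)$ is a lattice in $\SL_3(\R)$, and so is $\sigma_-(\Lambda)$. Hence $\Lambda$ has property (T). By the Borel density theorem, $\sigma_+(\Lambda)$ is Zariski dense in $\SL_3(\C)$. The same is true of $\sigma_0(\Lambda)$, which is the image of $\sigma_+(\Lambda)$ under a field automorphism of $\C$.

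The three embeddings identify $R^3\cong\Z^{12}$ with a lattice in $W\oplus W'$, where $W=\C^3$ and $W'=\R^3\oplus\R^3$. Consider the torus
$$X=(W\oplus W')/R^3.$$
Since $\sigma_+$ is injective, $W\cap R^3=\{0\}$. We may therefore regard $W$ as a $\sigma$-compact subset of $X$.

Let $t$ be multiplication by the unit $\beta=3-2\alpha^2$, which has norm $1$. Then $t$ commutes with $\Lambda$ and acts on $W$ as multiplication by $\theta=3+2\sqrt2$. No nontrivial power of $t$ lies in $\SL_3(R)$, so $\Gamma=\Lambda\times\langle t\rangle$ is a subgroup of $\SL_{12}(\Z)$. It acts on $X$ and on the dual group $\widehat X\cong\Z^{12}$. Put $G=\widehat X\rtimes\Gamma$. Then
\begin{equation}\label{G}
G\subset\Z^{12}\rtimes\SL_{12}(\Z)\subset\SL_{13}(\Z)\qquad\text{and}\qquad\Cs(G)=\Ct(X)\rtimes\Gamma.
\end{equation}

We will take $Y=W\setminus\{0\}$. This set is neither open nor closed in $X$, and the point is to show that it is nevertheless detected by an element of $\Cs(G)$. Fix $r>0$ so small that $\{(z,y)\in W\oplus W':\|z\|\leq r,\ \|y\|\leq r\}$ maps injectively into $X$, and identify this set with its image. For $0<\eta\leq r$, put
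$$N(\eta)=\{(z,y):\|z\|\leq r,\ 0<\|y\|\leq\eta\}\subset X.$$
The next lemma adapts the projective space argument for relative property (T), as found in \cite{burger,shalom}. The role of a compact Galois conjugate in such arguments is familiar from Cornulier's work \cite{cor}.

\begin{lemma}\label{thin}
There is an $\eta\in(0,r]$ such that $\mu(N(\eta))\leq1/2$ for every $\Lambda$-invariant probability measure $\mu$ on $X$.
\end{lemma}

\begin{proof}
A lattice in $\SL_3(\R)$ preserves no probability measure on $\mathbb P(\R^3)$, since averaging over the quotient by the lattice would produce an $\SL_3(\R)$-invariant one. The space $\mathbb P(W')$ is the union of the two $\Lambda$-invariant Borel sets $\{[y_1:y_2]:y_1\neq0\}$ and $\{[0:y_2]\}$, each of which maps equivariantly to a copy of $\mathbb P(\R^3)$. So $\Lambda$ preserves no probability measure on $\mathbb P(W')$. Let $S$ be a finite generating set of $\Lambda$. By weak* compactness, there is a $c>0$ such that
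$$\max_{s\in S}\|s_*\nu-\nu\|\geq c\|\nu\|$$
for every finite positive measure $\nu$ on $\mathbb P(W')$, where the norm is the total variation norm.

Choose $C>1$ with $\|s|_{W'}\|\leq C$ for all $s\in S$. Given $\mu$, put $m(\eta)=\mu(N(\eta))$, and let $\nu_\eta$ be the image of $\mu|_{N(\eta)}$ under $(z,y)\mapsto[y]$. Suppose that $C\eta\leq r$. Since $\Lambda$ acts isometrically on $W$, we have $sN(\eta)\subset N(C\eta)$ for $s\in S$. By the invariance of $\mu$, both $\nu_\eta$ and $s_*\nu_\eta$ are measures of mass $m(\eta)$ which are dominated by $\nu_{C\eta}$. Hence
$$c\,m(\eta)\leq\max_{s\in S}\|s_*\nu_\eta-\nu_\eta\|\leq2\big(m(C\eta)-m(\eta)\big).$$
It follows that $m(C^{-j}r)\leq(1+c/2)^{-j}$ for every $j\in\N$. This bound does not depend on $\mu$.
\end{proof}

\begin{prop}\label{detect}
There is a nonzero positive element $x\in\Cs(G)$ which detects $Y=W\setminus\{0\}$.
\end{prop}

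\begin{proof}
Let $\eta$ be as in Lemma \ref{thin}, and let $D=\{z\in W:\|z\|\leq r\}$. Define $f\in\Ct(X)$ by
$$f(z,y)=(1-\|z\|/r)(1-\|y\|/\eta)$$
on $D\cup N(\eta)$, and $f=0$ elsewhere. Choose a continuous function $\psi\colon[0,1]\to[0,1]$ which vanishes on $[0,1/2]\cup\{1\}$ and equals $1$ on $[3/4,\,1-1/(4\theta)]$. We will show that
$$x=\psi(pfp)$$
has the required properties.

Let $\pi$ be a representation of $\Cs(G)$ and write $\E=\E_\pi$. As $D$ is $\Lambda$-invariant, $\E(D)$ commutes with $\pi(p)$. The two terms of
$$\pi(pfp)=\pi(p)\E(f1_D)\pi(p)+\pi(p)\E(f1_{N(\eta)})\pi(p)$$
are therefore positive operators supported on $\E(D)$ and $1-\E(D)$, respectively. The spectral measure of a unit vector in the range of $\pi(p)$ is a $\Lambda$-invariant probability measure. So the second term has norm at most $1/2$ by Lemma \ref{thin}, and it is annihilated by $\psi$. In the first term, $\E(f1_D)$ commutes with $\pi(p)$ because $f1_D$ is $\Lambda$-invariant. Thus
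\begin{equation}\label{formula}
\pi(x)=\E(\chi)\pi(p),\qquad\text{where }\chi=\psi\circ(f1_D).
\end{equation}
The function $\chi$ takes values in $[0,1]$, vanishes outside $Y$, and equals $1$ on the shell
$$Y_0=\{z\in W:r/(4\theta)\leq\|z\|\leq r/4\}.$$

If $\E(Y)\pi(p)=0$, then $\pi(x)=0$ by \eqref{formula}. Suppose that $\E(Y)\pi(p)\neq0$. The sets $t^jY_0$, $j\in\Z$, cover $Y$, so $\E(t^jY_0)\pi(p)\neq0$ for some $j$. Since $t$ commutes with $p$, conjugating by $\pi(t)^{-j}$ shows that the projection $\E(Y_0)\pi(p)$ is nonzero. By \eqref{formula}, $\pi(x)$ acts as the identity on its range, and so $\|\pi(x)\|=1$. Hence $x$ detects $Y$.

Finally, represent $\Ct(X)\rtimes\Gamma$ on $\mathrm L^2(W)$, with $\Ct(X)$ acting by multiplication, $\Lambda$ by rotations and $t$ by the normalized dilation. Every radial function is a $\Lambda$-invariant vector supported on $Y$. Therefore $x\neq0$.
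\end{proof}

\begin{proof}[Proof of Theorem \ref{intro main}]
Define $\varphi\colon\Gamma\to\SU(3)$ by $\varphi(gt^j)=\sigma_0(g)$, and $F\colon Y\to S^5$ by $F(z)=z/\|z\|$. These satisfy the hypotheses of Theorem \ref{main thm}. So the element $x$ of Proposition \ref{detect} vanishes under every $*$-homomorphism from $\Cs(G)$ into an ultraproduct of exact C*-algebras. For $n\geq13$, Lemma \ref{subgroup} and \eqref{G} show that $\Cs(G)$ is a subalgebra of $\Cs(\SL_n(\Z))$, and $x$ is the required element.
\end{proof}

\begin{corollary}
The full C*-algebra of each of the following groups is not embeddable.
\begin{enumerate}
\item[(a)] Any discrete group which contains a finite index subgroup of $\SL_{13}(\Z)$.
\item[(b)] Any arithmetic subgroup of a connected almost $\Q$-simple algebraic $\Q$-group $\mathbf G$ of $\Q$-rank at least $13$, for instance $\mathrm{Sp}_{2n}(\Z)$ with $n\geq13$.
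\end{enumerate}
\end{corollary}

\begin{proof}
(a) This follows from Theorem \ref{intro main} and Lemma \ref{subgroup}.

(b) By \cite[Th\'eor\`eme 7.2]{bt}, $\mathbf G$ contains a connected split reductive $\Q$-subgroup whose roots are the non-multipliable relative roots of $\mathbf G$. This root system is irreducible of rank at least $13$, so its Dynkin diagram has a subdiagram of type $A_{12}$. We obtain a $\Q$-homomorphism $\SL_{13}\to\mathbf G$ with central kernel. It is injective on $\SL_{13}(\Q)$, which has trivial centre, and it carries a finite index subgroup of $\SL_{13}(\Z)$ into the given arithmetic group. Now apply (a).
\end{proof}

Over a larger ring of algebraic integers, smaller matrices suffice.

\begin{example}
The algebra $\Cs(\SL_4(\Z[2^{1/4}]))$ is not embeddable. Indeed, $\mathrm{Hom}_\Z(R,\Z)$ is a free $R$-module of rank one, generated by the functional which reads off the coefficient of $\alpha^3$. So we may identify $\widehat X$ with $R^3$ in such a way that $gt^j\in\Gamma$ acts as $\beta^{-j}(g^{\mathsf T})^{-1}$. The map
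$$(v,gt^{4j})\mapsto\begin{pmatrix}1_3&v\\0&1\end{pmatrix}\begin{pmatrix}\beta^{-j}(g^{\mathsf T})^{-1}&0\\0&\beta^{3j}\end{pmatrix}$$
then embeds a subgroup of index $4$ in $G$ into $\SL_4(R)$. Since $\Cs(G)$ is not embeddable, the assertion follows from Lemma \ref{subgroup}.
\end{example}

\end{document}
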